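\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A symplectic homotopy projective space]{Surgery along Local Circle Actions
and a Non-standard Symplectic Homotopy $\C P^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a closed symplectic manifold which is homotopy equivalent, but not
homeomorphic, to $\C P^3$. Its first Chern class is zero. Regluing it gives
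infinitely many simply connected symplectic manifolds with the Betti numbers of
$\C P^3$.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the rigidity of complex projective space among
symplectic manifolds. In K\"ahler geometry $\C P^n$ is recognized by its topology.
It is natural to ask whether a closed symplectic manifold with the homotopy type of
$\C P^n$ must be $\C P^n$, at least as a smooth manifold. We will show that the
answer is negative for $n=3$. We begin with a review of what is known.

Hirzebruch and Kodaira \cite{HK} and Yau \cite{Yau} proved that a K\"ahler manifold
homeomorphic to $\C P^n$ is biholomorphic to it. For $n\le 6$ a homotopy equivalence
is enough (see \cite{LW}). There is no shortage of smooth candidates for a
symplectic counterexample. By Wall's classification \cite{Wall}, the closed
manifolds homotopy equivalent to $\C P^3$ form a sequence, indexed by the integer
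$j$ in the formula $p_1=(4+24j)x^2$, where $x$ generates $H^2$. The standard one has
$j=0$.

The symplectic results obtained so far point towards rigidity. Taubes \cite{Taubes}
showed that every symplectic form on $\C P^2$ is standard up to scale and
diffeomorphism (see \cite{Salamon} for a survey of such uniqueness problems). Tolman
\cite{Tolman1} showed that a closed symplectic 6-manifold with $b_2=1$ and a
Hamiltonian circle action has the cohomology ring and Chern classes of one of four
Fano threefolds. In particular, a homotopy $\C P^3$ with such an action has $j=0$.

On the other hand, there are many non-K\"ahler symplectic 6-manifolds. Following the
programme of Smith, Thomas and Yau \cite{STY}, Fine and Panov \cite{FP1,FP2} found
simply connected ones with $c_1=0$ and $b_3=0$. These are resolutions of orbifolds,
and the exceptional divisors contribute to $b_2$. The difficulty is to remove the
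third homology and all but one class of the second homology at the same time, with
no torsion left over, and to keep the volume of the remaining class equal to one.
To our knowledge, no symplectic manifold homotopy equivalent but not diffeomorphic
to $\C P^n$ was known in any dimension.

Our method comes from Zung's integrable surgery \cite{Zung}, which extends the work
of Duistermaat \cite{Duistermaat} and Dazord and Delzant \cite{DD} to singular
fibrations. There a symplectic manifold is assembled from pieces which carry only
{\it local} circle actions. Once the pieces are fixed, the ways of gluing them are
measured by a discrete characteristic class. Changing that class leaves all local
invariants alone, but it changes the homology. In dimension four, with elliptic and
focus-focus singularities, this gives no new homotopy $\C P^2$ \cite{LS}. In
dimension six we will use the same principle along a single local circle action
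whose reduced spaces are K3 orbifolds. The Torelli theorem takes the place of Zung's
sheaf of local automorphisms, and the characteristic class becomes the relative
position of two sublattices of the K3 lattice. We choose the pieces so that the
volume is $1$ and the Euler characteristic is $4$. Then we choose the gluing so that
all superfluous homology disappears.

Here are the main results (see Subsection \ref{sub:main}).

\begin{thm}\label{thm:main}
There is a closed symplectic $6$-manifold $(X,\omega)$ which is homotopy equivalent
to $\C P^3$, such that $x=[\omega]$ generates $H^2(X,\Z)$ and
$$
\int_X x^3=1,\qquad c_1(X,\omega)=0,\qquad p_1(X)=-20\,x^2 .
$$
In particular, $X$ is not homeomorphic to $\C P^3$ and has no K\"ahler structure.
\end{thm}

\begin{thm}\label{thm:family}
There is an integer $c\ge1$ such that for every $m\ge0$ there is a closed simply
connected symplectic $6$-manifold $X_m$ with $c_1=0$, $b_3=0$ and
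$H_2(X_m,\Z)\cong\Z\oplus\Z/(1+mc)$. Thus simply connected symplectic manifolds
with the Betti numbers of $\C P^3$ have infinitely many homotopy types.
\end{thm}

We do not decide whether the standard smooth $\C P^3$ has an exotic symplectic form.

Several other ingredients are borrowed. The gluing itself is the symplectic sum of
Gompf \cite{Gompf}. Joining two threefolds along an anticanonical K3 surface is the
construction of Kawamata and Namikawa \cite{KN}. Hashimoto and Sano \cite{HS}
twisted it by automorphisms, and Kovalev \cite{Kovalev} used non-holomorphic
matchings in $G_2$ geometry. K3 surfaces and orbifolds were used as reduced spaces
by Kotschick \cite{Kotschick}, Tolman \cite{Tolman2}, and Jang and Tolman \cite{JT}.
Circle actions near a fixed surface were described by McDuff \cite{McDuff} and by
Guillemin and Sternberg \cite{GS}. A related way of killing homology in dimension
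six is the coisotropic surgery of Baldridge and Kirk \cite{BK}.

The paper has three further sections. Section \ref{sec:circle} collects the facts
about K3 orbifolds and circle actions which make the surgery possible; most of them
are known. Section \ref{sec:pieces} contains the main preparation: an explicit basis
of the K3 lattice, and the three pieces which are built from it. In Section
\ref{sec:surgery} we glue the pieces, compute the homology and the characteristic
classes, and prove the theorems.

\section{Circle actions over K3 orbifolds}\label{sec:circle}

Throughout, $\Lambda$ is an even unimodular lattice of signature $(3,19)$, and a
{\it root} is a vector of square $-2$. We fix an orientation of the positive
definite 3-planes in $\Lambda\otimes\R$, depending continuously on the plane. We
also fix a primitive sublattice $R\subset\Lambda$ which is an orthogonal sum of
negative definite root lattices of type $A$, with a choice of simple roots. Put
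$$L=\Lambda/R .$$
Orthogonal projection identifies $L$ with a lattice in $R^\perp\otimes\Q$, so $L$
has a rational intersection form. The letter $A$ without a subscript denotes $\Z$ or
a prime field $\F_p$.

\subsection{Marked K3 orbifolds}

A {\it marked K3 orbifold} is a normal complex surface $D$ whose minimal resolution
$\tilde D$ is a K3 surface, together with an isometry
$H^2(\tilde D,\Z)\cong\Lambda$ which sends the exceptional curves onto the simple
roots of $R$. Its {\it period} is the class $\Omega\in L\otimes\C$ of a holomorphic
2-form, up to a scalar. An orbifold line bundle on $D$ is determined by its
restriction to the smooth part $D_\reg$, hence by its Chern class in
$H^2(D_\reg,\Z)$, and every class occurs. The unit circle bundle is a manifold when
the local groups act freely on the unit circles.

\begin{lem}\label{lem:cohomology}
We have $H^1(D_\reg,A)=0$ and $H^2(D_\reg,A)=L\otimes A$. Let $e\in L$ be
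primitive, and suppose that the unit circle bundle $S$ of the line bundle with class
$e$ is a manifold. Then $H^1(S,A)=0$ and $H^2(S,A)=(L/\Z e)\otimes A$.
\end{lem}

{\it Proof}. The group $H^k(\tilde D,D_\reg;A)$ is $R\otimes A$ for $k=2$ and zero
for $k=1,3$. The map $R\otimes A\to\Lambda\otimes A$ is injective because $R$ is
primitive. This gives the first assertion. The exceptional orbits of $S$ have
codimension 4, so removing them does not change $H^1$ or $H^2$. The second assertion
now follows from the Gysin sequence over $D_\reg$. $\blacksquare$

We will use the Torelli theorem and the surjectivity of the period map in the
following form, due to Morrison \cite{Morrison} and Kobayashi and Todorov \cite{KT}
(see \cite{Huybrechts} for smooth K3 surfaces).

\begin{quote}
{\bf (T1)} {\it Let $\Omega\in L\otimes\C$ and $\kappa\in L\otimes\R$ satisfy
$\Omega^2=\Omega\cdot\kappa=0$, $\Omega\cdot\bar\Omega>0$ and $\kappa^2>0$. There is
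a marked K3 orbifold with period $\Omega$ on which $\kappa$ is the class of an
orbifold K\"ahler form if and only if every root of $\Lambda$ orthogonal to $\Omega$
and $\kappa$ lies in $R$. It is unique up to isomorphism.}
\end{quote}

\begin{quote}
{\bf (T2)} {\it All periods in $L\otimes\C$ near that of a marked K3 orbifold are
realized by a continuous family of complex structures on the same smooth orbifold.
In this family, being a K\"ahler class is an open condition on real
$(1,1)$-classes.}
\end{quote}

\begin{define}
An orbifold symplectic form $\sigma$ on a marked K3 orbifold is {\it standard} if it
tames the complex structure, the $(1,1)$-part of $[\sigma]$ is a K\"ahler class, and
the frame $([\sigma],{\rm Re}\,\Omega,{\rm Im}\,\Omega)$ is positively oriented.
\end{define}

The next statement is well known for smooth K3 surfaces (see e.g. \cite{LN}).

\begin{prop}\label{prop:torelli}
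Let $\sigma,\sigma'$ be standard forms on marked K3 orbifolds $D,D'$, with the same
class $\kappa\in L\otimes\R$. Then there is an orbifold symplectomorphism
$(D,\sigma)\to(D',\sigma')$ which induces the identity on $L$.
\end{prop}

{\it Proof}. Consider the periods $\Omega$ for which
$(\kappa,{\rm Re}\,\Omega,{\rm Im}\,\Omega)$ is a positively oriented basis of a
positive definite 3-plane. They form a connected manifold: it fibers, with open
hemispheres as fibers, over the contractible space of positive 3-planes containing
$\kappa$. Let $\mathcal T$ be the subset on which no root outside $R$ is orthogonal
to the 3-plane. Such a root has nonzero image in $L$, so we have removed countably
many submanifolds of codimension 2. Hence $\mathcal T$ is connected.

By (T1), each $\Omega\in\mathcal T$ determines a marked K3 orbifold on which the
$(1,1)$-part of $\kappa$ is K\"ahler. It carries a standard form of class $\kappa$,
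namely a K\"ahler form plus the real part of a holomorphic 2-form. The taming forms
in a given class form a convex set. So by Moser's theorem the marked symplectic
orbifold obtained in this way depends only on $\Omega$, up to isomorphism. Taming is
an open condition, so by (T2) this isomorphism class is locally constant on
$\mathcal T$. It is therefore constant. $\blacksquare$

\subsection{Gluing}\label{sub:gluing}

Let $M$ be a compact symplectic 6-manifold with boundary. We say that a boundary
component $S$ has {\it type} $(D,\sigma,\cL)$ if it is the unit circle bundle of an
orbifold line bundle $\cL\to D$ and the symplectic form restricts on $S$ to the
pull-back of $\sigma$. By the coisotropic neighborhood theorem, the form on a collar
of $S$ is $\sigma+d(\tau\alpha)$. Here $\alpha$ is a connection form with integral
$1$ over a generic fiber, so that $[d\alpha]=-c_1(\cL)$, and $\tau$ is the
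Hamiltonian of the local circle action, with $S=\{\tau=0\}$. We call $S$ an
{\it upper} boundary if the collar is $\{\tau\le0\}$, and a {\it lower} boundary if
it is $\{\tau\ge0\}$.

\begin{lem}\label{lem:glue}
Consider an upper boundary of type $(D,\sigma,\cL)$ and a lower boundary of type
$(D',\sigma',\cL')$. Suppose that $\sigma,\sigma'$ are standard,
$[\sigma]=[\sigma']$, and $c_1(\cL)=c_1(\cL')$ in $L$. Then the two boundaries can
be glued symplectically, by a map of circle bundles covering a diffeomorphism which
induces the identity on $L$.
\end{lem}

{\it Proof}. The symplectomorphism of Proposition \ref{prop:torelli} lifts to the
circle bundles, since their Chern classes agree. With corresponding connection
forms, the two collars are the two halves of the same model. $\blacksquare$

Lower boundaries arise as follows. Let $Y$ be a closed K\"ahler orbifold of complex
dimension 3 with isolated singular points. Let $D\subset Y$ be a complex suborbifold
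of codimension one which contains all of them, and suppose that the unit normal
bundle of $D$ is a manifold. By the symplectic neighborhood theorem, the form near
$D$ is $\sigma+d(\pi r^2\alpha)$, where $r$ is the radius in the normal bundle and
$\sigma$ is the restriction of the form to $D$. Taking $\tau=\pi r^2$ as a
coordinate, we see that $Y\setminus D$ is the interior of a compact symplectic {\it
manifold} $Y^\circ$. Its boundary is a lower boundary of type
$(D,\sigma,\cO(D)|_D)$.

\subsection{A circle action with fixed spheres}\label{sub:wall}

Let $\sigma$ be a standard form of class $h$ on a marked K3 orbifold $D$. Let
$C\subset D_\reg$ be a disjoint union of smooth rational curves $C_j$. Let
$\cL_1,\cL_2$ be smooth orbifold line bundles, of classes $e_1,e_2$ with
$e_1+e_2=[C]$, whose unit circle bundles are manifolds. Choose Hermitian metrics and
connections on them so that $\cL_1\otimes\cL_2$ is $\cO(C)$ with its Chern
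connection. Let $s$ be the holomorphic section of $\cO(C)$ which defines $C$. On
$\cL_1\oplus\cL_2$ put
$$
\omega=\sigma+d\big(\pi|u_1|^2\alpha_1+\pi|u_2|^2\alpha_2\big),\qquad
t=\pi(|u_2|^2-|u_1|^2),
$$
where $\alpha_1,\alpha_2$ are the connection forms. For small $\delta,\eps>0$ define
$$
W=\{(u_1,u_2):\ u_1u_2=\delta s,\ |t|\le\eps\}.
$$

\begin{lem}\label{lem:wall}
$(W,\omega)$ is a compact symplectic manifold. It has a circle action with
Hamiltonian $t$ and fixed set $C$. Its boundary components $S_1=\{t=-\eps\}$ and
$S_2=\{t=\eps\}$ are upper boundaries of types $(D,\sigma_i,\cL_i)$, where
$\sigma_i$ is standard of class $h-\eps e_i$. Moreover
$$
\int_W\omega^3=3\sum_{i=1,2}\int_0^\eps(h-\tau e_i)^2\,d\tau .
$$
\end{lem}

{\it Proof}. The connections define an almost complex structure $J$ on
$\cL_1\oplus\cL_2$, and $\omega$ tames $J$ near the zero section. The covariant
derivative of $u_1u_2-\delta s$ is complex linear. It is surjective along $W$,
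because $\nabla s\neq0$ on $C$. The singular points of $\cL_1\oplus\cL_2$ lie in the
zero section and have $s\ne0$, so they are not in $W$. Thus $W$ is an almost complex
manifold. It is close to the zero section for small $\delta,\eps$, so it is
symplectic. The function $t$ generates the action
$(u_1,u_2)\mapsto(e^{-2\pi i\theta}u_1,e^{2\pi i\theta}u_2)$, whose fixed set in $W$
is $\{u_1=u_2=s=0\}$.

On a level $t=-\tau<0$ we have $u_1\ne0$, and $u_1/|u_1|$ identifies this level with
the unit circle bundle of $\cL_1$. On it,
$$
\pi|u_1|^2\alpha_1+\pi|u_2|^2\alpha_2=\tau\alpha_1+\pi|u_2|^2(\alpha_1+\alpha_2),
$$
and the last term is the pull-back of a smooth 1-form on $D$. So the reduced form
has class $h-\tau e_1$. The maximal complex subspace of the tangent space to the
level projects to $TD$ by a complex linear isomorphism. Hence the reduced form tames
the complex structure of $D$. The other two conditions for being standard are open,
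so they hold for small $\tau$. Rotation of $\cL_1$ has Hamiltonian $-t$, which is
maximal on $S_1$. The same arguments apply to $t>0$, with the indices exchanged.
Integration over the levels gives the volume. $\blacksquare$

\section{The lattice and the three pieces}\label{sec:pieces}

\subsection{A basis of the K3 lattice}\label{sub:lattice}

Put
$$
(r_0,r_1,\dots,r_5)=(1,5,4,3,5,2).
$$
These are the denominators of the Farey sequence
$\frac01,\frac15,\frac14,\frac13,\frac25,\frac12$. Hence
\begin{equation}\label{eq:farey}
\sum_{j=1}^5\frac1{r_{j-1}r_j}=\frac12 ,
\end{equation}
and this identity will give the volume. Let $R_k$ be the negative definite root
lattice $A_{r_k-1}$, so that $R_0=0$, and let $R=R_1\oplus\dots\oplus R_5$. It has
rank 14 and determinant 600. For $k\ge1$, let $\rho_k$ be a simple root at one end
of the Dynkin diagram of $R_k$.

Define $\Lambda$ to be the free Abelian group generated by the simple roots of $R$
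and eight more vectors
$$
H,\ \theta_1,\ \theta_3,\ \theta_5,\ \theta_2,\ \theta_4,\ C_1,\ C_2 .
$$
The vectors $H,C_1,C_2$ are orthogonal to $R$. The vector $\theta_j$ has product $1$
with $\rho_j$, product $1$ with $\rho_{j-1}$ if $j>1$, and product $0$ with the
other simple roots. The Gram matrix of the eight vectors, in the above order, is
$$
\begin{pmatrix}
4&0&0&0&4&1&7&7\\
0&-2&0&0&1&1&3&6\\
0&0&-2&0&0&-1&2&-2\\
0&0&0&-2&1&-1&1&2\\
4&1&0&1&-2&0&-1&2\\
1&1&-1&-1&0&-2&0&-3\\
7&3&2&1&-1&0&-2&0\\
7&6&-2&2&2&-3&0&-2
\end{pmatrix}.
$$
Thus $T_j=R_{j-1}+\Z\theta_j+R_j$ is a root lattice of type $A_{r_{j-1}+r_j-1}$. The
lattices $T_1,T_3,T_5$ are mutually orthogonal, and so are $T_2,T_4$.

Let $\xi_j$ be the projection of $\theta_j$ to $R^\perp\otimes\Q$. The product
$\xi_i\cdot\xi_j$ is $\theta_i\cdot\theta_j$ plus $(r_k-1)/r_k$ for each $R_k$ met
by both vectors. So the basis $H,\xi_1,\xi_3,\xi_5,\xi_2,\xi_4,C_1,C_2$ of $L$ has
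Gram matrix
\begin{equation}\label{eq:gram}
\renewcommand{\arraystretch}{1.2}
\begin{pmatrix}
4&0&0&0&4&1&7&7\\
0&-\frac65&0&0&\frac95&1&3&6\\
0&0&-\frac7{12}&0&\frac34&-\frac13&2&-2\\
0&0&0&-\frac7{10}&1&-\frac15&1&2\\
4&\frac95&\frac34&1&-\frac9{20}&0&-1&2\\
1&1&-\frac13&-\frac15&0&-\frac8{15}&0&-3\\
7&3&2&1&-1&0&-2&0\\
7&6&-2&2&2&-3&0&-2
\end{pmatrix}.
\end{equation}

\begin{lem}\label{lem:unimodular}
$\Lambda$ is even and unimodular of signature $(3,19)$.
\end{lem}

{\it Proof}. All basis vectors have even squares. The upper left $4\times4$ block of
(\ref{eq:gram}) has signature $(1,3)$ and determinant $-49/25$. Its Schur complement
is $\frac1{84}B$, where
$$
B=\begin{pmatrix}
54&-18&42&360\\
-18&25&-57&69\\
42&-57&129&-105\\
360&69&-105&2379
\end{pmatrix}.
$$
The upper left $2\times2$ block of $B$ is positive definite with determinant $1026$.
Its Schur complement in $B$ is
$$
\frac{28}{57}\begin{pmatrix}-2&87\\87&-3870\end{pmatrix},
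$$
which is negative definite since $2\cdot3870-87^2=171$. So $B$ has signature $(2,2)$
and determinant $1026\cdot(28/57)^2\cdot171=42336=84^4/1176$. Therefore $\Lambda$
has signature $(3,19)$ and determinant $600\cdot(-49/25)/1176=-1$. $\blacksquare$

We now name some classes in $L$:
\begin{align*}
h&=H-\xi_1-\xi_3-\xi_5,& H'&=h+\xi_2+\xi_4,\\
e_1&=4H-6\xi_1-7\xi_3-7\xi_5,& e_2&=5H'-9\xi_2-8\xi_4=5h-4\xi_2-3\xi_4 .
\end{align*}
Both $e_1$ and $e_2$ are primitive. From (\ref{eq:gram}) we read off
\begin{equation}\label{eq:h}
h^2=\tfrac{91}{60},\qquad h\cdot\xi_j=-\xi_j^2>0,\qquad H'^2=\tfrac52,\qquad
H'\cdot\xi_2=H'\cdot\xi_4=0 .
\end{equation}
Next put
$$
C=e_1+e_2=9H-11\xi_1-12\xi_3-12\xi_5-4\xi_2-3\xi_4 .
$$
The products of $C$ with the basis of $L$ are $(17,3,5,5,-3,6,-2,-2)$. They are
integers, so by unimodularity $C$ is a vector of $\Lambda$ orthogonal to $R$. We
also get $C^2=-6$. Hence $C_1$, $C_2$ and $C_3=C-C_1-C_2$ are mutually orthogonal
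roots, and
\begin{equation}\label{eq:areas}
h\cdot C_1=h\cdot C_2=1,\qquad h\cdot C_3=2 .
\end{equation}

Finally, put
$\ell=H-\theta_1+\theta_2-\theta_3+\theta_4-\theta_5-\rho_5\in\Lambda$. Then
$\ell=H'-\frac12\rho_5$, so $\ell^2=2$ and $\ell\cdot\rho_5=1$, and $\ell$ is
orthogonal to $T_2$ and $T_4$. Each of the following orthogonal sums is spanned by
part of a basis of $\Lambda$, and so is primitive:
\begin{align*}
\hat N_0&=R\oplus\Z C_1\oplus\Z C_2\oplus\Z C_3,\\
\hat N_1&=\Z H\oplus T_1\oplus T_3\oplus T_5
&&(T_1\cong A_5,\ T_3\cong T_5\cong A_6),\\
\hat N_2&=(\Z\ell+\Z\rho_5)\oplus T_2\oplus T_4
&&(T_2\cong A_8,\ T_4\cong A_7).
\end{align*}
The last two have signatures $(1,17)$ and $(1,16)$. Their images in $L$ are
$$
N_1=\langle H,\xi_1,\xi_3,\xi_5\rangle,\qquad N_2=\langle H',\xi_2,\xi_4\rangle .
$$

\subsection{Two anticanonical surfaces}\label{sub:surfaces}

For $i=1,2$, take a very general period $\Omega_i$ orthogonal to $\hat N_i$.
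Replacing it by its conjugate if necessary, we may assume that
$(h,{\rm Re}\,\Omega_i,{\rm Im}\,\Omega_i)$ is positively oriented. There is a
marked smooth K3 surface $\tilde D_i$ with this period, and its Picard lattice is
$\hat N_i$. After changing the marking by a sign and by reflections, we may assume
the following. On $\tilde D_1$ the class $H$ is nef, and the curves orthogonal to it
are the simple roots of $T_1,T_3,T_5$. On $\tilde D_2$ the class $H'$ is nef, and
the curves orthogonal to it are $\rho_5$ and the simple roots of $T_2,T_4$. Let
$D_i$ be the marked K3 orbifold obtained from $\tilde D_i$ by contracting the simple
roots of $R$.

\begin{lem}\label{lem:ampleD}
The class $h$ is ample on $D_1$ and on $D_2$.
\end{lem}

{\it Proof}. By (\ref{eq:h}) and Nakai's criterion, we only have to show that
$h\cdot\gamma>0$ for the irreducible curves $\gamma\subset\tilde D_i$ which are not
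orthogonal to $H$ or $H'$ respectively. These curves satisfy $\gamma^2\ge-2$.

On $\tilde D_1$ write $\gamma=dH+v$, with $d\ge1$ and
$v\in T_1\oplus T_3\oplus T_5$. Then $-v^2\le4d^2+2\le6d^2$. Since
$-(\xi_1+\xi_3+\xi_5)^2=149/60$, the Cauchy--Schwarz inequality gives
$$h\cdot\gamma\ge4d-\sqrt{149/10}\;d>0.$$

On $\tilde D_2$ write $\gamma=d\ell+m\rho_5+v$, with $d\ge1$ and
$v\in T_2\oplus T_4$. Then
\begin{equation}\label{eq:curve}
\gamma^2=\tfrac52d^2-2(m-\tfrac d2)^2+v^2\ge-2 ,
\end{equation}
so $-v^2\le\frac92d^2$. Since $-(\xi_2+\xi_4)^2=59/60<1$, we get
$h\cdot\gamma\ge\frac52d-\sqrt{9/2}\;d>0$. $\blacksquare$

Put $V_1=\PP^3$, and let $V_2$ be the weighted projective space $\PP(1,1,1,2)$. The
only singular point of $V_2$ is its vertex, which is of type $\C^3/\pm1$.

\begin{lem}\label{lem:models}
Contracting $T_1,T_3,T_5$ in $\tilde D_1$ gives a quartic $\bar D_1\subset V_1$, and
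$\cO(1)$ pulls back to $H$. Contracting $T_2,T_4,\rho_5$ in $\tilde D_2$ gives a
quintic $\bar D_2\subset V_2$, and $\cO(1)$ pulls back to $H'$. The curve $\rho_5$
goes to the vertex, and near the vertex $\bar D_2$ is a suborbifold of $V_2$.
\end{lem}

{\it Proof}. We use the following results of Saint-Donat \cite{SD} about a nef class
on a K3 surface. A class of square 4 which has degree at least 3 on all elliptic
curves maps the surface onto a normal quartic. A class of square 2 which has degree
at least 2 on all elliptic curves gives a double plane branched along a sextic. In
both cases exactly the curves of degree zero are contracted. The first assertion
follows, since $H\cdot\hat N_1=4\Z$.

For a curve $\gamma$ as in (\ref{eq:curve}) we have $|m-d/2|\le3d/2$, so
$\ell\cdot\gamma=2d+m\ge d$. Hence $\ell$ is nef, and the curves orthogonal to it
are those of $T_2,T_4$. If $\ell\cdot\gamma=1$ then $d=1$ and $m=-1$, so
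$\gamma^2<0$ and $\gamma$ is not elliptic. Thus contracting $T_2,T_4$ gives a double
plane $w^2=f_6$.

The curve $\rho_5$ has degree one and misses the singular points of this double
plane. So it has equations $x=w+f_3=0$, where $x$ is linear, and $f_6=f_3^2+xf_5$.
The forms $x,f_3,f_5$ have no common zero, since that would be a singular point on
$\rho_5$. Let $y$ be the coordinate of weight 2 on $V_2$, and define
$$
\bar D_2=\{xy^2+2f_3y-f_5=0\}\subset V_2 .
$$
Blowing up the vertex of $V_2$ gives a $\PP^1$-bundle over $\PP^2$. The proper
transform of $\bar D_2$ is a finite double cover of $\PP^2$ with discriminant
$f_3^2+xf_5$. It is therefore our double plane, with $w=xy+f_3$, and it meets the
exceptional divisor along $\rho_5$. In the orbifold chart $y=1$ at the vertex the
equation of $\bar D_2$ has linear part $x$. Finally, $\cO(1)$ pulls back to
$\ell+\frac12\rho_5=H'$. $\blacksquare$

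\subsection{The two ends}

The point of $\bar D_i$ which corresponds to $T_j$ is a smooth point of $V_i$. In
local analytic coordinates, $\bar D_i$ is given there by $xy=z^{a+b}$, where
$(a,b)=(r_{j-1},r_j)$. Note that $a$ and $b$ are coprime. We blow up $V_i$ at this
point with weights $(a,b,1)$ on $(x,y,z)$. The exceptional divisor $E_j$ is
$\PP(a,b,1)$, with normal bundle $\cO(-1)$, so $E_j^3=1/(ab)$. Both the discrepancy
of $E_j$ and the multiplicity of $\bar D_i$ along $E_j$ are equal to $a+b$.

In the chart $x=\tilde x^a$, $y=\tilde x^b\tilde y$, $z=\tilde x\tilde z$, the
blow-up is the quotient of $\C^3$ by $\Z/a$ acting with weights $(-1,b,1)$. The
proper transform of $\bar D_i$ is $\{\tilde y=\tilde z^{a+b}\}$. It is a suborbifold
with an $A_{a-1}$ point, and $\Z/a$ acts freely on its normal circle. The chart
centered at the $y$-axis is similar, with $a$ and $b$ exchanged. The third chart is
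smooth, and in it the proper transform is $\{\tilde x\tilde y=1\}$, which is
transversal to $E_j$.

So the proper transform is a crepant partial resolution of the $A_{a+b-1}$ point. It
has a single exceptional curve, with $a-1$ contracted curves on one side and $b-1$
on the other. Exchanging the coordinates $x$ and $y$ reverses the chain, so we may
assume that this curve is $\theta_j$.

Let $Y_1$ be the blow-up of $V_1$ at the points with $j=1,3,5$, and let $Y_2$ be the
blow-up of $V_2$ at the points with $j=2,4$. They are projective orbifolds. By what
we have just said, the proper transform of $\bar D_i$ is the marked K3 orbifold
$D_i$. It is anticanonical, it contains all singular points of $Y_i$, its unit
normal bundle is a manifold, and $E_j$ restricts to $\xi_j\in L$. We write $H$ and
$H'$ also for the pull-backs of $\cO(1)$ to $Y_1$ and $Y_2$. Then
$$
D_1=4H-6E_1-7E_3-7E_5,\qquad D_2=5H'-9E_2-8E_4 ,
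$$
so the normal bundle of $D_i$ has class $e_i$. The classes
$$
h_1=H-E_1-E_3-E_5,\qquad h_2=H'-E_2-E_4
$$
both restrict to $h$.

\begin{lem}\label{lem:ampleY}
The class $h_i$ is ample on $Y_i$. Moreover,
$$
h_1^3+h_2^3=1,\qquad c_2(Y_1)\cdot h_1+c_2(Y_2)\cdot h_2=6 ,
$$
where $c_2$ is the orbifold Chern class.
\end{lem}

{\it Proof}. We have
$$
4h_1=D_1+2E_1+3E_3+3E_5,\qquad 5h_2=D_2+4E_2+3E_4 .
$$
The support of each of these effective divisors is the preimage of the ample divisor
$\bar D_i$, so it meets every curve in $Y_i$. The class $h_i$ is ample on $D_i$ by
Lemma \ref{lem:ampleD}, and it restricts to $\cO(1)$ on each $E_j$. So $h_i$ is
positive on every curve. Cutting by the effective divisor, we see that $h_i^2$ is
positive on every surface and that $h_i^3>0$. By Nakai's criterion $h_i$ is ample.

Since $H^3=1$ and $H'^3=\frac12$, formula (\ref{eq:farey}) gives
$h_1^3+h_2^3=1+\frac12-\frac12$. Next, $c_2(Y_1)\cdot H=6$ and
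$c_2(Y_2)\cdot H'=\frac92$, as on $V_1$ and $V_2$. On $E=\PP(a,b,1)$ we have
$$
c_2(Y_i)\cdot E=c_2(E)+c_1(E)\cdot E|_E=\frac{ab+a+b}{ab}-\frac{a+b+1}{ab}
=1-\frac1{ab}.
$$
So the second sum is $6+\frac92-(5-\frac12)=6$. $\blacksquare$

For small $\eps>0$ the class $h_i-\eps D_i$ is still ample, and we give $Y_i$ an
orbifold K\"ahler form in this class. Its restriction to $D_i$ is standard, of class
$h-\eps e_i$. As in Subsection \ref{sub:gluing}, we obtain two compact symplectic
manifolds $Y_1^\circ$ and $Y_2^\circ$ with lower boundaries.

\begin{lem}\label{lem:caps}
The group $\pi_1(Y_i^\circ)$ is normally generated by a generic circle fiber of the
boundary. We have $H^1(Y_i^\circ,A)=0$ and
$H^2(Y_i^\circ,A)=(N_i/\Z e_i)\otimes A$, and restriction to the boundary is induced
by the inclusion $N_i\subset L$. Also $\chi(Y_1^\circ)=0$ and $\chi(Y_2^\circ)=-2$.
\end{lem}

{\it Proof}. The smooth part of $V_2$ is a line bundle over $\PP^2$. So for $i=1,2$,
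the smooth part of $V_i$ minus the centers of the blow-ups is simply connected, and
its $H^2$ is generated by $\cO(1)$. This set is the complement of the divisors $E_j$
in $Y_{i,\reg}$. Hence $Y_{i,\reg}$ is simply connected, and the first assertion
follows.

The smooth part of $E_j$ is simply connected, because it contains $\C^2$ as a
Zariski open subset. The Gysin sequence for the divisors $E_j$ then shows that
$H^2(Y_{i,\reg},A)$ is free on $\cO(1)$ and the $E_j$. So restriction to $D_{i,\reg}$
identifies it with $N_i\otimes A$. Now apply the Gysin sequence for
$D_{i,\reg}\subset Y_{i,\reg}$, using Lemma \ref{lem:cohomology} and the primitivity
of $e_i$. This gives the cohomology of $Y_i^\circ$.

Each blow-up adds 2 to the Euler characteristic, so $\chi(Y_1)=10$ and
$\chi(Y_2)=8$. Finally $\chi(D_i)=24-14=10$. $\blacksquare$

\subsection{The middle piece}

\begin{lem}\label{lem:middle}
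There is a marked K3 orbifold $D_0$ with a standard form of class $h$, on which
$C_1,C_2,C_3$ are the classes of disjoint smooth rational curves in the smooth part.
\end{lem}

{\it Proof}. The space spanned by $\hat N_0$ and $h$ has signature $(1,17)$, so
there is a period orthogonal to it. We choose one which forms a positively oriented
frame with $h$. Move it slightly to a very general period $\Omega_0$ orthogonal to
$\hat N_0$ only. The vectors of $\Lambda$ orthogonal to $\Omega_0$ are then exactly
those of $\hat N_0$. The $(1,1)$-part $\kappa$ of $h$ has positive square, and
$\kappa\cdot C_j=h\cdot C_j>0$ by (\ref{eq:areas}). The roots of $\hat N_0$ are
those of $R$ and the $\pm C_j$. So (T1) gives a marked K3 orbifold $D_0$ with period
$\Omega_0$ and K\"ahler class $\kappa$. Adding the real part of a holomorphic 2-form
to a K\"ahler form gives a standard form of class $h$.

The Picard lattice $\hat N_0$ of $\tilde D_0$ is negative definite. So the
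irreducible curves of $\tilde D_0$ are smooth and rational, and their classes are
the simple roots of $\hat N_0$ determined by effectivity. These are the simple roots
of $R$ and $C_1,C_2,C_3$. Orthogonality gives the disjointness. $\blacksquare$

The local groups act freely on the unit circles of the line bundles with classes
$e_1,e_2$. Indeed, this holds on $D_1$ and $D_2$ respectively, and by Proposition
\ref{prop:torelli} it holds on $D_0$ too, since all three orbifolds have standard
forms of class $h$. We have $e_1+e_2=C_1+C_2+C_3$. Thus Subsection \ref{sub:wall},
applied to $D_0$, gives our third piece $W$. We fix one $\eps$ which is small enough
for all three pieces.

\section{Surgery and characteristic classes}\label{sec:surgery}

\subsection{The manifolds $X(g)$}

Let $G$ be the group of isometries of $\Lambda$ which fix $R$ pointwise, fix $h$ and
$e_2$, and preserve the orientation of positive 3-planes. Given $g\in G$, compose
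the marking of $D_2$ with $g$. The form on $D_2$ remains standard of class
$h-\eps e_2$, and the normal bundle keeps the class $e_2$, while $N_2$ is replaced
by $gN_2$. By Lemmas \ref{lem:glue} and \ref{lem:wall} we can form a closed
symplectic manifold
$$
X(g)=Y_1^\circ\ \cup_{S_1}\ W\ \cup_{S_2}\ Y_2^\circ .
$$
Different choices of gluing maps are possible, and what follows holds for all of
them. The manifolds $X(g)$ are made of the same pieces for all $g$. The invariant
which separates them is the following.

\begin{define}
The {\it index} $n(g)$ of the gluing is the index of
$N_1+\langle C_1,C_2,C_3\rangle+gN_2$ in $L$. We put $n(g)=0$ if it is infinite.
\end{define}

The basis of $L$ in (\ref{eq:gram}) is contained in
$N_1+\langle C_1,C_2\rangle+N_2$. Therefore
\begin{equation}\label{eq:index}
n({\rm id})=1 .
\end{equation}

\subsection{Homology}

\begin{prop}\label{prop:homology}
The manifold $X=X(g)$ is simply connected and $\chi(X)=4$. If $n(g)\ne0$, then
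$H^2(X,\Z)\cong\Z$ and $H^3(X,\Z)\cong\Z/n(g)$.
\end{prop}

{\it Proof}. Let $\Delta_j\subset W$ be the part of $\{u_2=0\}$ which lies over
$C_j$. It is a disk bundle over $C_j$ of codimension 2 in $W$, and its boundary is
the preimage of $C_j$ in $S_1$. The complement $\{u_2\ne0\}$ of the $\Delta_j$
deformation retracts onto $S_2$, by increasing $|u_2|$. Put $X_+=W\cup Y_2^\circ$.
Then $X_+\setminus\bigcup\Delta_j$ deformation retracts onto $Y_2^\circ$.

In particular $\pi_1(Y_2^\circ)\to\pi_1(X_+)$ is onto. The circle action on $W$ has
fixed points, so its orbits are contractible in $W$. By Lemma \ref{lem:caps}, $X_+$
is simply connected. The same holds for $Y_1^\circ\cup W$, and hence for $X$. The
fixed set of the action consists of three spheres, so $\chi(W)=6$ and
$\chi(X)=0+6-2=4$.

The Gysin sequence for the $\Delta_j$ reads
$$
0\to A^3\to H^2(X_+,A)\to H^2(Y_2^\circ,A)\to0 .
$$
So $H^2(X_+,A)$ is free of rank 5, while $H^2(Y_1^\circ,A)$ is free of rank 3. These
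ranks do not depend on $A$. By the universal coefficient theorem, $H^3(X_+,\Z)$ and
$H^3(Y_1^\circ,\Z)$ have no torsion.

We now restrict to $H^2(S_1,\Z)=L/\Z e_1$. The class of $\Delta_j$ restricts to
$\pm C_j$. An orbifold line bundle on $Y_2$ restricts on $S_2$ to the pull-back of a
line bundle on $D_0$ with class in $gN_2$. So it extends over $W$ as the pull-back
of that same bundle. These extensions and the $\Delta_j$ generate $H^2(X_+,\Z)$.
Hence the image of $H^2(X_+,\Z)$ in $L/\Z e_1$ is generated by $gN_2$ and the $C_j$.
The image of $H^2(Y_1^\circ,\Z)$ is generated by $N_1$, which contains $e_1$.

Since $H^1(S_1,\Z)=0$, the Mayer--Vietoris sequence is
$$
0\to H^2(X,\Z)\to\Z^3\oplus\Z^5\to\Z^7\to H^3(X,\Z)\to
H^3(Y_1^\circ,\Z)\oplus H^3(X_+,\Z).
$$
Suppose that $n(g)\ne0$. The map to $\Z^7$ has a cokernel of order $n(g)$, so
$H^2(X,\Z)\cong\Z$. Then $\chi(X)=4$ gives $b_3=0$. So $H^3(X,\Z)$ is finite, it maps
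to zero in the last group, and it equals that cokernel. The cokernel is cyclic,
because $L/(N_1+\langle C_1,C_2,C_3\rangle)$ is generated by $\xi_2,\xi_4$ with the
single relation $4\xi_2+3\xi_4=0$. $\blacksquare$

\subsection{Volume and Chern classes}

\begin{prop}\label{prop:classes}
If $n(g)\ne0$, then $[\omega]$ is an integral class $x$ on $X=X(g)$, and
$$
\int_Xx^3=1,\qquad c_1(X)=0,\qquad\int_Xp_1(X)\,x=-20 .
$$
\end{prop}

{\it Proof}. The line bundles of classes $h_1$ on $Y_1^\circ$, $h$ on $W$ and $h_2$
on $Y_2^\circ$ are isomorphic over $S_1$ and $S_2$. They glue to a line bundle, whose
Chern class we call $x$. On $Y_1^\circ$ the classes $x$ and $[\omega]$ both restrict
to the image of $h$ in $(N_1/\Z e_1)\otimes\R$, which is nonzero. Since $b_2(X)=1$,
restriction to $Y_1^\circ$ is injective on $H^2(X,\R)$. Hence $x=[\omega]$. As $D_1$
is anticanonical, $c_1$ vanishes on $Y_1^\circ$. So $c_1(X)=0$, because
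$H^2(X,\Z)$ has no torsion.

The volume of $Y_i^\circ$ is
$$
(h_i-\eps D_i)^3=h_i^3-3\int_0^\eps(h-\tau e_i)^2\,d\tau .
$$
By Lemmas \ref{lem:wall} and \ref{lem:ampleY}, the total volume is $h_1^3+h_2^3=1$.

It remains to compute $p_1=2\,\ch_2$. Near $S_i$, the complex bundle $TX$ is the sum
of the trivial line spanned by the circle action and the pull-back of $TD_0$. Choose
a connection on $TX$ which near $S_i$ is the sum of the trivial connection and a
pull-back connection. We integrate $\ch_2\wedge\omega$ over each piece. Let
$\chi_0$ denote the orbifold Chern number $c_2(D_0)$, which is also $c_2(D_i)$.

On $Y_i\setminus D_i$ the bundle and its connection extend across $D_i$, and the
extension is the logarithmic tangent bundle. Its second Chern character is
$\ch_2(TY_i)-\frac12D_i^2=-c_2(Y_i)$. By adjunction $c_2(Y_i)\cdot D_i=\chi_0$. So
$Y_i^\circ$ contributes
$$
-c_2(Y_i)\cdot(h_i-\eps D_i)=-c_2(Y_i)\cdot h_i+\eps\chi_0 .
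$$

On $W$, the generator of the action and the projection to $D_0$ give a complex
$\C\to TW\to TD_0$, which is exact away from the fixed spheres. The bundle $TW$ is
the kernel of a surjection $TD_0\oplus\cL_1\oplus\cL_2\to\cL_1\otimes\cL_2$, namely
the derivative of $u_1u_2-\delta s$. So, in K-theory relative to the boundary, our
complex equals the Koszul complex
$$
\C\to\cL_1\oplus\cL_2\to\cL_1\otimes\cL_2
$$
of the section $(-u_1,u_2)$. This section vanishes transversally along the fixed
spheres, with complex linear derivative. Hence $\ch_2(TD_0)-\ch_2(TW)$, as a
relative class, is Poincar\'e dual to the fixed spheres. Their total area is
$h\cdot C=4$. The pull-back of the form $\ch_2(TD_0)$, multiplied by $\omega$, has
integral $-2\eps\chi_0$ over $W$. So $W$ contributes $-4-2\eps\chi_0$.

Adding the three contributions and using Lemma \ref{lem:ampleY}, we obtain
$\int_X\ch_2\,x=-6-4=-10$. $\blacksquare$

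\subsection{Proofs of the theorems}\label{sub:main}

{\it Proof of Theorem \ref{thm:main}}. Take $X=X({\rm id})$. By (\ref{eq:index}),
Proposition \ref{prop:homology} and Poincar\'e duality, $X$ is simply connected and
has the integral cohomology groups of $\C P^3$. By Proposition \ref{prop:classes} we
have $\int_X x^3=1$, so $x,x^2,x^3$ are generators and $H^*(X,\Z)=\Z[x]/(x^4)$. The
map $X\to\C P^\infty$ which classifies $x$ can be deformed into the 6-skeleton
$\C P^3$. It then induces an isomorphism on integral cohomology, so it is a homotopy
equivalence by Whitehead's theorem.

Proposition \ref{prop:classes} also gives $c_1=0$ and $p_1=-20x^2$. Thus $X$ is the
manifold with $j=-1$ in Wall's sequence. Since $p_1(\C P^3)=4x^2$, and rational
Pontryagin classes are topological invariants by Novikov's theorem, $X$ is not
homeomorphic to $\C P^3$. A K\"ahler manifold homotopy equivalent to $\C P^3$ is
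$\C P^3$ \cite{LW}, so $X$ has no K\"ahler structure. $\blacksquare$

\medskip

{\it Proof of Theorem \ref{thm:family}}. Define $\varphi:L\to\Z$ by
$\varphi=3a_2-4a_4$, where $a_2,a_4$ are the coefficients of $\xi_2,\xi_4$ in the
basis of (\ref{eq:gram}). Its kernel is $N_1+\langle C_1,C_2,C_3\rangle$. Put
$z=-\xi_2-\xi_4$. Then $\varphi(z)=1$, and $h,e_2,z$ form a basis of $N_2$. Hence
$$n(g)=|\varphi(gz)|\qquad(g\in G).$$

The lattice $\hat N_2^\perp$ has signature $(2,3)$. By Meyer's theorem it contains
an isotropic vector, so its isotropic vectors span it over $\Q$. The function
$\varphi$ does not vanish on it, because $C_1-\frac{20}9\xi_2$ is orthogonal to
$\hat N_2$ and $\varphi$ takes the value $-20/3$ there. So there is
$f\in\hat N_2^\perp$ with $f^2=0$ and $\varphi(f)\ne0$.

Choose a nonzero $v\in\hat N_2$ orthogonal to $R$, $h$ and $e_2$. Then $v\cdot f=0$.
Also $v\cdot z\ne0$, because $N_2$ is nondegenerate. Choose the sign of $v$ so that
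the integer $c=-(v\cdot z)\varphi(f)$ is positive. The Eichler transvection
\begin{equation}\label{eq:eichler}
g(y)=y+(y\cdot f)v-(y\cdot v)f-\tfrac12v^2\,(y\cdot f)f
\end{equation}
is an isometry of $\Lambda$ which fixes $R$, $h$ and $e_2$. It is unipotent, so it
preserves the orientation of positive 3-planes, and thus $g\in G$. Since
$z\cdot f=0$, we have $g^mz=z-m(z\cdot v)f$. Therefore $n(g^m)=1+mc$. By
Propositions \ref{prop:homology} and \ref{prop:classes}, the manifolds
$X_m=X(g^m)$ have the required properties. $\blacksquare$

\medskip

Remark: The following interpretation was not used in the proofs, but it is what
suggested them. Suppose that $f$ is the fiber class of a Lagrangian torus fibration
of the reduced space. Since $e_2\cdot f=0$, a collar of $S_2$ is then fibered by
Lagrangian 3-tori. Translating the 2-torus fibers by a section acts on the lattice
by a transvection of the form (\ref{eq:eichler}). Regluing the collar by such a
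translation is an integrable surgery in the sense of \cite{Zung}, and it changes the
Chern class of the system. This is why the volume and the Chern numbers of $X(g)$ do
not depend on $g$, while the homology does.

\end{document}
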